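\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\capped}{\tilde c}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}

\title{Sharp approximation thresholds for Directed Steiner Tree\\ and Steiner $k$-Median}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best approximation ratio, including its leading constant, for Directed Steiner Tree and Group Steiner Tree at running times from large quasi-polynomial to subexponential. For instances of size $m$ with $n$ terminals, the ratio achievable in time $m^L$ is $\max_q \rho_q\ln(n/L^q)$, where $\rho_1=1$ and $1/\rho_{q+1}=1-e^{-1/\rho_q}$. For $L=n^{o(1)}$ this is asymptotic to $\ln^2 n/(8\ln L)$. For instances of fixed depth $q$, such as non-metric $q$-level Facility Location, the best polynomial-time ratio is $\rho_q\ln n$. The lower bounds assume the Satisfiability Hypothesis and $\mathrm{P}\ne\mathrm{NP}$, respectively. The algorithms are deterministic. They apply to a common generalization of these problems and non-metric $k$-Median, where they exceed the budget by the stated factors and lose nothing in assignment cost.
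\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of \emph{Steiner $k$-Median} consists of a directed graph $G=(V,E)$ with a root $r$ and arc lengths $\ell(e)\ge0$, a \emph{budget} $k>0$, a set $W$ of \emph{customers}, and an arbitrary cost $c_{vj}\in[0,\infty]$ for each vertex $v$ and customer $j$. A \emph{solution} is a subgraph $T$ containing $r$ in which $r$ reaches every vertex. Its \emph{size} is its total length $\ell(T)$, and its \emph{cost} is $c(T)=\sum_{j\in W}\min_{v\in T}c_{vj}$. The \emph{depth} of the instance is the largest number of arcs on a path from $r$. Write $n=|W|$, write $m$ for the bit length of the instance, and write $\lambda^*$ for the least cost of a solution of size at most $k$.

As in~\cite{Young25}, an \emph{$\alpha$-size-approximation algorithm} must return a solution of size at most $\alpha k$ and cost at most $\lambda^*$.

When $G$ is a star with unit lengths, the problem is non-metric $k$-Median. When every cost is $0$ or $\infty$, each customer is a \emph{group} of vertices that the solution must reach, and size approximation is ordinary approximation. This case contains Set Cover, Group Steiner Tree (with edge or vertex weights), and Directed Steiner Tree. Instances of depth $q$ contain non-metric $q$-level Facility Location.

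For Set Cover the best ratio is known exactly. In polynomial time it is $(1\pm o(1))\ln n$~\cite{Feige,DS,Mos}. In time $\exp(n^{\gamma})$ it is $(1-\gamma\pm o(1))\ln n$~\cite{CKW,CHK}. A line of work on $k$-Median~\cite{LV,Young00,CKNY,Young25} seeks the same guarantee with arbitrary costs. Its latest step, by Young~\cite{Young25}, is size ratio $1+2\ln(n/k)$, and he asks whether the leading constant can be lowered. We study the leading constant for the whole family of problems above.

For fixed depth $q$, ratio $O(q\log n)$ is achievable in polynomial time~\cite{KP,Charikar,GKR,Rothvoss}. For unbounded depth, Halperin and Krauthgamer~\cite{HK} prove hardness $\log^{2-\eps}n$. Grandoni, Laekhanukit and Li~\cite{GLL} obtain ratio $O(\log^2n/\log\log n)$ in quasi-polynomial time (see also~\cite{CP,GN}), and show that this order is optimal under hypotheses that include the Projection Games Conjecture. For longer running times, Cygan, Kortsarz and Laekhanukit~\cite{CKL} give nearly matching bounds on the exponent of $\log n$ for Group Steiner Tree. For shorter ones, Hajiaghayi and Yun~\cite{HY} and Belgi and Nutov~\cite{BNa}, among others, recently found the exponents in the tradeoff between time and superpolylogarithmic ratios for Directed Steiner Tree. Undirected edge-weighted Group Steiner Tree now has ratio $O(\log^2 n)$ in polynomial time~\cite{BNb}.

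We know of only one earlier result that fixes the leading constant for Directed Steiner Tree. Cygan, Halld\'orsson and Kortsarz~\cite{CHK} show that the Set Cover ratio $(1-\gamma)\ln n$ is achievable in time $\exp(\tilde O(n^\gamma))$ when $\gamma\ge1/2$.

\smallskip

To state our results, define
\begin{equation}\label{eq:def}
\rho_1=1,\qquad \frac1{\rho_{q+1}}=1-e^{-1/\rho_q},\qquad
\Phi(n,L)=\max_{q\ge1}\ \rho_q\ln\frac{n}{L^q}.
\end{equation}
Our main result (Corollary~\ref{cor:general} and Theorem~\ref{thm:SH}) is that \emph{the best ratio in time $m^L$ is $\Phi(n,L)$}. For every $\eps>0$ there is a $C$ such that, throughout the range $(\ln n)^C\le L\le n^{1-\eps}$, Steiner $k$-Median has a deterministic $(1+\eps)\Phi(n,L)$-size-approximation algorithm running in time $m^L$. Ratio $(1-\eps)\Phi(n,L)$ is impossible in that time, even for Group Steiner Tree on trees, unless the Satisfiability Hypothesis fails. So all of the unbounded-depth problems above have the same threshold.

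For $L=n^{o(1)}$ the threshold is
\[
\Phi(n,L)=\Big(\frac18+o(1)\Big)\frac{\ln^2 n}{\ln L}.
\]
For $L=n^\gamma$ it is $\ln n$ times a piecewise linear function of $\gamma$ with infinitely many pieces (Table~\ref{table:pieces}). In particular, Directed Steiner Tree has the same threshold as Set Cover exactly when $\gamma\ge 1/(e+1)$.

Our second result (Corollary~\ref{cor:fixed} and Theorem~\ref{thm:NP}) is that \emph{for fixed depth $q$, the best polynomial-time ratio is $(\rho_q\pm o(1))\ln n$}, unless $\mathrm P=\mathrm{NP}$. For two-level Facility Location this is $\frac{e}{e-1}\ln n$. For $k$-Median the algorithm has size ratio $\ln(n/k)+O(\log\log(n/k))$, so the constant in Young's question is $1$.

\begin{table}[ht]
\centering
\begin{tabular}{c|cccc}
$q$ & $1$ & $2$ & $3$ & $4$\\ \hline
$\rho_q$ & $1$ & $1.582$ & $2.134$ & $2.673$\\
range of $\gamma$ & $[0.269,\,1)$ & $[0.171,\,0.269]$ & $[0.126,\,0.171]$ & $[0.100,\,0.126]$
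\end{tabular}
\caption{In each range, the threshold for time $m^{n^\gamma}$ is $\rho_q(1-q\gamma)\ln n$. Values are rounded.}
\label{table:pieces}
\end{table}

\section{Preliminaries}\label{sec:prelim}

Fix an instance, with all finite data rational. Assume that $\lambda^*<\infty$, since otherwise the root alone is an acceptable answer. Let $\dist$ denote shortest-path distance. Delete every vertex $v$ with $\dist(r,v)>k$. This removes no solution of size at most $k$ and changes no remaining distance from $r$. A union of solutions is a solution, and the definition of cost applies to any set of vertices.

For problems stated without a budget, we try every power of $1+1/n$ in the relevant range as $k$, and also try the solution made of everything reachable at length zero. This adds a polynomial factor to the time and a factor $1+1/n$ to the ratio.

Appendix~\ref{sec:appendix} proves the next two lemmas.

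\begin{lemma}\label{lem:rho}
Let $2\le L\le n$, let $u=\log_L n$, and let $0<\eps<1$.
\begin{enumerate}
\item[(i)] For all $q\ge1$, $\ (q+1)/2\le\rho_q\le\min\{q,\ (q+1)/2+(\ln q)/6\}$.
\item[(ii)] If $u\ge2$, then $u/8\le\Phi(n,L)/\ln n\le u/8+1/2+(\ln u)/6$.
\item[(iii)] If $L\le n^{1-\eps}$, then $\Phi(n,L)\ge(\eps/8)\,u\ln n$, and every $q$ attaining the maximum in \eqref{eq:def} has $\ln(n/L^q)\ge(\eps/8)\ln n$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cut}
Given a solution $T$, one can find in polynomial time at most $1+\ell(T)/k$ solutions, each of size at most $3k$, that together contain every vertex of $T$.
\end{lemma}

Both algorithms represent solutions by an and/or tree. Representations of this kind are used in~\cite{GLL} and \cite[Theorem 12.4]{HY}.

\begin{definition}[choice tree]\label{def:choice}
A \emph{choice tree} is a rooted tree whose nodes alternate between \emph{options} and \emph{tasks}. The root is an option. The children of an option are its \emph{subtasks}. The children of a task are its options, and there is at least one. The \emph{level} of an option is the number of tasks above it, and $Q\ge1$ denotes an upper bound on the levels. Each option $a$ has a length $\ell(a)\ge0$ and a vertex set $V(a)\subseteq V$. The vertex set of the root option contains $r$.

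A \emph{plan} is a set $P$ of options formed by starting with the root and including exactly one option for each subtask of each included option. Put $\ell(P)=\sum_{a\in P}\ell(a)$ and $V(P)=\bigcup_{a\in P}V(a)$. We require that every plan $P$ can be turned, in polynomial time, into a solution that contains $V(P)$ and has size at most $\ell(P)$.
\end{definition}

\begin{figure}[ht]
\[
\begin{array}{rl@{\qquad}l}
\text{minimize} & \sum_{a,j}c_{aj}\,y_{aj}\\[4pt]
\text{subject to} & x_{\mathrm{root}}=1,\quad \sum_a\ell(a)\,x_a\le k\\[3pt]
& \sum_{b\text{ an option of }t}\ x_b=x_a & (\text{each subtask $t$ of each option } a)\\[3pt]
& \sum_a y_{aj}=1 & (\text{each customer }j)\\[3pt]
& \sum_{b\preceq a}y_{bj}\le x_a & (\text{each option $a$ and customer }j)\\[3pt]
& x,y\ge0
\end{array}
\]
\caption{The linear program (LP) of a choice tree. Here $b\preceq a$ means that option $b$ equals $a$ or lies below it, and $c_{aj}=\min_{v\in V(a)}c_{vj}$. Variables $y_{aj}$ with $c_{aj}=\infty$ are omitted.}
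\label{fig:LP}
\end{figure}

Call a choice tree \emph{faithful} if its LP (Figure~\ref{fig:LP}) has a solution of cost at most $\lambda^*$. This holds whenever some plan $P$ has $\ell(P)\le k$ and $c(V(P))\le\lambda^*$: let $x$ be the indicator of $P$, and assign each customer to a cheapest option of $P$.

Given an LP solution $(x,y)$, a \emph{random plan} is drawn from the top down, in the manner of Garg, Konjevod and Ravi~\cite{GKR}. Each subtask of an included option $a$ independently takes its option $b$ with probability $x_b/x_a$. Option $a$ is then included with probability $x_a$, so $\E[\ell(P)]\le k$.

The constants $\rho_q$ enter through the following lemma.

\begin{lemma}[survival]\label{lem:survival}
Let $q\ge1$, let $A$ be a set of options of level at most $q$, and let $j$ be a customer. Let $f$ be the sum of $y_{bj}$ over the options $b$ that lie at or below a member of $A$. Then a random plan misses $A$ with probability at most $e^{-f/\rho_q}\le 1-f/\rho_{q+1}$.
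\end{lemma}

\begin{proof}
By convexity and \eqref{eq:def},
\begin{equation}\label{eq:chord}
e^{-z/\rho_h}\le 1-z/\rho_{h+1}\qquad\text{for } 0\le z\le1 \text{ and } h\ge 1.
\end{equation}
Consider an option $a$ of level $i\le q$ that has $x_a>0$ and no proper ancestor in $A$. Let $f_ax_a$ be the part of $f$ contributed by options $b\preceq a$. The LP gives $f_a\le1$. Let $\mu_a$ be the probability, given that $a$ is included, that no member of $A$ at or below $a$ is included. We show by downward induction on $i$ that $\mu_a\le1-f_a/\rho_{q-i+1}$.

If $a\in A$, then $\mu_a=0$. If $a\notin A$ and $i=q$, then $f_a=0$. Otherwise $f_a=\sum_t\sum_{b\in t}(x_b/x_a)f_b$, where $t$ ranges over the subtasks of $a$, and $b$ over the options of $t$ with $x_b>0$. The subtasks are independent, so
\begin{equation}\label{eq:step}
\mu_a\ \le\ \prod_t\Big(1-\sum_{b\in t}\frac{x_b}{x_a}\cdot\frac{f_b}{\rho_{q-i}}\Big)\ \le\ e^{-f_a/\rho_{q-i}},
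\end{equation}
and \eqref{eq:chord} completes the induction. Finally, either the root is in $A$, or \eqref{eq:step} applies to it with $i=0$ and $f_a=f$.
\end{proof}

The next lemma, also proved in the appendix, removes the randomness.

\begin{lemma}\label{lem:derand}
Let $M\ge1$ and $\mu\ge0$, and let $g_{vj}\in[0,\infty]$ be given, with each $g_{rj}$ finite. In time polynomial in $M$ and the size of the data, one can find plans $P_1,\dots,P_M$ for which
\[
\mu\sum_{i=1}^M\ell(P_i)+\sum_{j\in W}\min\big\{g_{vj}: v\in V(P_1)\cup\dots\cup V(P_M)\big\}
\]
is at most its expectation over independent random plans.
\end{lemma}

\section{Fixed-depth algorithm}\label{sec:fixed}

This section rounds the LP of any faithful choice tree, then applies the rounding at fixed depth. Section~\ref{sec:general} uses the same rounding with a different choice tree. Until Corollary~\ref{cor:fixed}, ``polynomial time'' allows polynomial dependence on the size of the choice tree and on the parameters $Q$, $M$ and $1/\delta$.

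The rounding has two phases. The first makes a capped version of the cost at most $\lambda^*$. The second ensures that no customer pays more than its cap. This division follows Young~\cite{Young25}. Our caps differ from his: each is a quantile of the customer's fractional assignment, in the spirit of the filtering of Lin and Vitter~\cite{LV}.

Fix an LP solution $(x,y)$ of cost at most $\lambda^*$, and fix $\delta\in(0,1/2]$.

\begin{definition}[caps]
For $\theta\ge0$ let $f_j(\theta)=\sum_{a:\,c_{aj}\le\theta}y_{aj}$. The \emph{cap} $\theta_j$ of customer $j$ is the least $\theta$ with $f_j(\theta)\ge1-\delta$. A vertex $v$ \emph{serves} $j$ if $c_{vj}\le\theta_j$. An option or solution serves $j$ if one of its vertices does. The \emph{capped cost} is
\[
\capped(T)=\sum_{j\in W}\capped_j(T),\qquad\text{where}\quad \capped_j(T)=\min\Big(\theta_j,\ \min_{v\in T}c_{vj}\Big).
\]
\end{definition}

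\begin{theorem}[first phase]\label{thm:first}
In polynomial time one can find a solution $T$ with $\ell(T)=O(Q\log(1/\delta))\,k$ and $\capped(T)\le\lambda^*$.
\end{theorem}

\begin{proof}
Let $N=4(Q+1)\lceil\log_2(1/\delta)\rceil$. For $0\le t\le N$ define the pessimistic estimator
\[
\Psi_t(T)=\sum_{j\in W}\int_0^{\capped_j(T)}\Big(1-\frac{f_j(\theta)}{2Q+2}\Big)^t\,d\theta .
\]
It depends only on the vertex set of $T$, and $\Psi_0=\capped$. The integrands are step functions, so $\Psi_t$ is easy to compute. Start with $T=\{r\}$, and for $t=N,N-1,\dots,1$ do the following.
\begin{enumerate}\itemsep0pt
\item Let $g=\Psi_{t-1}(T)-\Psi_t(T)$, which is nonnegative.
\item Find a plan $P$ for which $\Psi_{t-1}(T\cup V(P))+g\,\ell(P)/k$ is at most its expectation.
\item Turn $P$ into a solution, and split that into pieces by Lemma~\ref{lem:cut}.
\item Add to $T$ the piece that decreases $\Psi_{t-1}$ the most.
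\end{enumerate}
Step 2 is Lemma~\ref{lem:derand} with $M=1$, where $g_{vj}$ is the $j$th term of $\Psi_{t-1}(T\cup\{v\})$. The final size is at most $3Nk$. We show that $\Psi_t(T)\le\lambda^*$ whenever $t$ iterations remain.

Initially the integrand is at most $\delta^{2f_j(\theta)}$, and $f_j(\theta)<1-\delta$ for $\theta<\theta_j$. The inequality $\delta^{2f}\le1-f$ holds at $f=0$ and at $f=1-\delta$, so by convexity it holds in between. Hence
\[
\Psi_N(\{r\})\le\sum_j\int_0^\infty\big(1-f_j(\theta)\big)\,d\theta=\sum_{a,j}c_{aj}\,y_{aj}\le\lambda^*.
\]

Now consider iteration $t$. By Lemma~\ref{lem:survival} and $\rho_{Q+1}\le Q+1$, a random plan has a vertex $v$ with $c_{vj}\le\theta$ with probability at least $f_j(\theta)/(Q+1)$. So adding the vertices of a random plan decreases $\Psi_{t-1}$, in expectation, by at least
\[
\sum_j\int_0^{\capped_j(T)}\Big(1-\frac{f_j(\theta)}{2Q+2}\Big)^{t-1}\frac{f_j(\theta)}{Q+1}\,d\theta=2g .
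\]
Since $\E[\ell(P)]\le k$, the plan found in Step 2 decreases $\Psi_{t-1}$ by at least $g\,(1+\ell(P)/k)$. For each customer, that decrease is achieved by a single vertex, which lies in one of the pieces. There are at most $1+\ell(P)/k$ pieces, so the best of them decreases $\Psi_{t-1}$ by at least $g$. The new value of $\Psi_{t-1}$ is therefore at most the old value of $\Psi_t$.
\end{proof}

For the second phase, draw $M\ge1$ independent random plans. Let $D_j$ be the least distance from a vertex of one of these plans to a vertex that serves $j$.

\begin{theorem}[second phase]\label{thm:second}
In polynomial time one can find a solution $T'$ that serves every customer and has size at most $Mk+\sum_j\E[D_j]$. With $T$ from Theorem~\ref{thm:first}, the solution $T\cup T'$ has cost at most $\lambda^*$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:derand} with $\mu=1$, where $g_{vj}$ is the least distance from $v$ to a vertex that serves $j$. Take the union of the solutions for the $M$ plans. Then \emph{polish} it by adding, for each customer, a shortest path from this union to a vertex that serves the customer. The size is as claimed. Every customer is served, so $c(T\cup T')\le\capped(T)\le\lambda^*$.
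\end{proof}

\begin{corollary}\label{cor:fixed}
Let $R=\max_v\dist(r,v)\le k$ and $\nu=\max(16,\,nR/k)$. Instances of depth $q\ge 1$ have a deterministic size-approximation algorithm with ratio $\rho_q\ln\nu+O(q\log\log\nu)$ and running time $m^{O(q)}$.
\end{corollary}

\begin{proof}
Build a choice tree with $Q=q$. It has an option for each path from $r$, and the trivial path is the root. The vertex set of such an option is the last vertex of the path, and its length is that of the last arc. The option has one subtask for each arc that extends the path. That subtask has two options: the extended path, and an idle option with no vertices, no length and no subtasks.

This choice tree has size $m^{O(q)}$. It is faithful, because an optimal solution can be pruned to an out-tree, whose paths from $r$ determine a plan.

Take $\delta=1/\lceil\log_2\nu\rceil$, and take an integer $M$ that exceeds $\rho_q\ln\nu/(1-\delta)$ by at most $2$. Then $M=\rho_q\ln\nu+O(q)$. Apply Lemma~\ref{lem:survival} to the options that serve $j$. It gives $\Pr[D_j>0]\le e^{-M(1-\delta)/\rho_q}\le1/\nu$. Also $D_j\le R$, so $\sum_j\E[D_j]\le nR/\nu\le k$. Now use Theorems~\ref{thm:first} and~\ref{thm:second}.
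\end{proof}

\section{General algorithm}\label{sec:general}

This section removes the bound on the depth. We build a choice tree in which each level splits the optimal solution into pieces that are $L$ times smaller. A plan that follows a customer's assignment for only $q$ levels then comes within distance $O(k/L^{q+1})$ of serving that customer. Polishing takes advantage of this at every level at once.

\begin{theorem}\label{thm:general}
Let $n\ge16$, let $L$ be an integer with $2\le L\le n$, and let $Q=\lceil\log_L4n\rceil$. Steiner $k$-Median has a deterministic size-approximation algorithm with ratio
\[
\Phi(n,L)+O(Q\log\log n)
\]
and running time $m^{O(LQ^2)}$. If every cost is $0$ or $\infty$, the ratio is $\Phi(n,L)+O(Q)$.
\end{theorem}

Call an integer function $L(n)$ \emph{$(C,\eps)$-regular} if it is nondecreasing, is computable in time $n^{O(1)}$, and for all large $n$ satisfies
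\[
(\ln n)^C\le L(n)\le n^{1-\eps}\qquad\text{and}\qquad L(n+1)\le2L(n).
\]
Bounds stated in terms of $L(n)$ are required to hold for all large $n$.

\begin{corollary}\label{cor:general}
For every $\eps\in(0,1)$, every sufficiently large $C$, and every $(C,\eps)$-regular $L$, Steiner $k$-Median has a deterministic $(1+\eps)\Phi(n,L(n))$-size-approximation algorithm that runs in time $m^{L(n)}$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Give each vertex $n$ copies that have the same costs and are joined to it, in both directions, by arcs of length zero. The new instance is equivalent to the old one. We work in its metric closure, where $(v,w)$ is an arc of length $\dist(v,w)$ whenever that distance is finite.

\paragraph{The choice trees.}
A task is labeled by a level $i\in\{0,\dots,Q\}$ and a pair $(u,Z)$ with $u\in Z\subseteq V$. It asks that $u$ be connected to all of $Z$. Its options are all pairs $(S,F)$ such that
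\begin{itemize}\itemsep0pt
\item $S$ is an out-tree rooted at $u$ that contains $Z$;
\item $S$ has at most $6L$ vertices outside $Z$, each within distance $2k/L^i$ from $u$;
\item $F$ is a set of arcs of $S$, and contains all of them if $i=Q$.
\end{itemize}
The vertex set of this option is that of $S$. The option \emph{buys} the arcs in $F$, and its length is their total length. If $i<Q$, it has one subtask $(u',Z')$ of level $i+1$ for each component of $S-F$, where $u'$ is the root of the component and $Z'$ is its vertex set. Every task has an option, namely buying the star from $u$ to the rest of $Z$.

We form one choice tree for each option of the level-$0$ task $(r,\{r\})$, with that option as its root. Nodes with equal labels are not merged. Each $S$ has at most $6L(Q+1)$ arcs, so each task has $m^{O(LQ)}$ options. The choice trees therefore have total size $m^{O(LQ^2)}$.

Consider a plan and one of its options $(S,F)$, chosen for a task $(u,Z)$. We claim that the arcs bought at or below this option connect $u$ to every vertex of the plan's options at or below it. This is clear at level $Q$. At a smaller level it holds by induction for the root of each component of $S-F$, and the arcs of $F$ link these components into an out-tree from $u$. So the arcs bought by a plan give the solution that Definition~\ref{def:choice} requires.

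Each vertex of a level-$i$ option, $i\ge1$, is within distance $2k/L^i$ from some vertex of the option above it. Summing over the levels gives the following property.
\begin{equation}\label{eq:radius}
\text{If $a$ has level $q$ and $b\preceq a$, then every vertex of $V(b)$ is within $4k/L^{q+1}$ from $V(a)$.}
\end{equation}

\paragraph{One of the choice trees is faithful.}
Take an optimal solution that is an out-tree, and mark a cheapest vertex of it for each customer. Repeatedly delete unmarked leaves other than $r$. Use the copies to give every vertex at most two children. Then bypass every unmarked vertex, other than $r$, that has one child.

The resulting out-tree $T^*$ has size at most $k$ and cost at most $\lambda^*$. At most $n-1$ of its vertices have two children, and the others are marked or equal to $r$. So it has fewer than $2n$ arcs. Give each arc $e$ the \emph{weight} $\ell(e)/k+1/(2n)$. The total weight is less than $2$.

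We build a plan from the top down. Each of its level-$i$ tasks $(u,Z)$ comes with a subtree $H$ of $T^*$ that is rooted at $u$, contains $Z$, and has weight $w<2/L^i$. For the level-$0$ task, $H=T^*$.

To choose the option, split $H$ as follows. While the component of $u$ has weight more than $w/L$, take a lowest vertex in that component whose subtree (within the component) has weight more than $w/L$. Remove the at most three arcs at that vertex. Each round takes weight more than $w/L$ out of the component of $u$. So the set $F$ of removed arcs has at most $3L$ members. Every component of $H-F$ has weight at most $w/L$.

Let $S$ be the out-tree on $Z$ and the endpoints of $F$ in which the parent of a vertex is its nearest proper ancestor among these vertices. Then $S$ contains $F$ and has at most $6L$ vertices outside $Z$. All are within distance $\ell(H)<2k/L^i$ from $u$. The root of each component of $H-F$ is $u$ or the head of an arc of $F$, so it belongs to $S$. Hence the components of $S-F$ correspond to those of $H-F$ and have the same roots. For $i<Q$ we choose the option $(S,F)$ and pass each component of $H-F$ to its subtask.

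At level $Q$ the weight is less than $2/L^Q\le1/(2n)$. So $H$ is a single vertex, and we choose the option consisting of that vertex. The resulting plan contains every vertex of $T^*$ and buys each arc of $T^*$ once. Its choice tree is therefore faithful. The algorithm solves the LP of every choice tree and keeps one of least cost.

\paragraph{Size.}
Write $\Phi=\Phi(n,L)$. Take $\delta=1/\lceil\log_2n\rceil$, and take an integer $M\ge 1$ that exceeds $\Phi/(1-\delta)$ by at most $2$. Lemma~\ref{lem:rho}(i) gives $\Phi\le Q\ln n$, so $M=\Phi+O(Q)$.

Fix a customer $j$ and a level $q\in\{1,\dots,Q\}$. Let $A$ consist of the options of level at most $q$ that serve $j$, together with the level-$q$ ancestors of all other options that serve $j$. By \eqref{eq:radius}, if one of the $M$ plans meets $A$, then $D_j\le4k/L^{q+1}$. By Lemma~\ref{lem:survival} and the definition of $\Phi$,
\[
\Pr\big[D_j>4k/L^{q+1}\big]\ \le\ e^{-M(1-\delta)/\rho_q}\ \le\ e^{-\Phi/\rho_q}\ \le\ L^q/n .
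\]
Every plan contains the root, so \eqref{eq:radius} also shows that $D_j\le4k/L$ always. Therefore
\[
\E[D_j]\ \le\ \frac{4k}{L^{Q+1}}+\sum_{q=1}^Q\frac{4k}{L^q}\cdot\frac{L^q}{n}\ \le\ \frac{(4Q+1)k}{n}.
\]
So the second phase has size at most $(M+4Q+1)k=(\Phi+O(Q))k$. The first phase adds $O(Q\log\log n)k$. If every cost is $0$ or $\infty$, then all caps are zero and the first phase can be skipped.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
Write $L=L(n)$, and apply Theorem~\ref{thm:general} with $L'=\lfloor L/\lceil\log_2n\rceil^3\rfloor$. For large $n$ the time is at most $m^L$, and $L'\ge L^{1-4/C}$.

Let $q$ attain the maximum in $\Phi(n,L')$. Then $q\ln L'\le\ln n$, so $q\ln(L/L')\le\frac4{C-4}\ln n$. By Lemma~\ref{lem:rho}(iii),
\[
\Phi(n,L)\ \ge\ \rho_q\Big(\ln\frac{n}{L'^{\,q}}-\frac{4\ln n}{C-4}\Big)\ \ge\ \Big(1-\frac{32}{\eps(C-4)}\Big)\Phi(n,L').
\]
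The same lemma shows that the additive term in Theorem~\ref{thm:general} is $o(\Phi(n,L'))$. So the ratio is at most $(1+\eps)\Phi(n,L)$ when $C$ and $n$ are large.
\end{proof}

\section{Lower bounds}\label{sec:lower}

This section shows that both algorithms have the best possible leading term. The hard instances are instances of Group Steiner Tree on trees. Adding a terminal for each group, with zero-length arcs from the group's vertices, turns them into instances of Directed Steiner Tree with the same $n$.

The \emph{Satisfiability Hypothesis}~\cite{SH} says that for no $\delta>0$ can 3-SAT with $s$ clauses be decided in deterministic time $2^{O(s^{1-\delta})}$. It is weaker than the Exponential Time Hypothesis. It is also the hypothesis of~\cite{HY,BNa}, who note that it is compatible with the recent subexponential algorithms for 3-SAT.

\begin{theorem}\label{thm:SH}
Assume the Satisfiability Hypothesis. For every $\eps\in(0,1)$, every sufficiently large $C$, and every $(C,\eps)$-regular $L$, Group Steiner Tree on trees has no deterministic $(1-\eps)\Phi(n,L(n))$-size-approximation algorithm that runs in time $m^{L(n)}$. This holds even on instances with $\ln m\le(\ln n)^{c_0}$, for an absolute constant $c_0$.
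\end{theorem}

\begin{theorem}\label{thm:NP}
Assume $\mathrm P\ne\mathrm{NP}$. For every fixed $q\ge1$ and $\eps>0$, Group Steiner Tree on trees of depth $q$ has no deterministic polynomial-time $(\rho_q-\eps)\ln n$-size-approximation algorithm.
\end{theorem}

Both proofs use a product of set systems, shaped like that of Halperin and Krauthgamer~\cite{HK}. What makes the bounds sharp is the choice of arc lengths. They are the coefficients of tangent lines to $1-e^{-x}$ at the points $1/\rho_h$.

\begin{definition}
A \emph{set system} $(U,\cS,\kappa)$ is an indexed family $\cS$ of subsets of $U$, with a positive integer $\kappa$. It is \emph{coverable} if some $\kappa$ of its sets cover $U$. It has \emph{gap $g$} if every cover uses at least $g\kappa$ sets. It is \emph{$\zeta$-diffuse} if, for every $x\ge0$, any $x\kappa$ of its sets cover at most a fraction $1-e^{-x}+\zeta$ of $U$.
\end{definition}

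\begin{lemma}[product]\label{lem:product}
Given $q\ge1$, a rational $\zeta\in(0,1)$, an outer system $(U_1,\cS_1,\kappa_1)$ and an inner system $(U,\cS,\kappa)$, one can build a Group Steiner instance on a tree of depth $q$, with $|U_1||U|^{q-1}$ groups, $|\cS_1||\cS|^{q-1}$ leaves, and a budget $k\le1/\rho_q+3q\zeta$, such that the following hold.
\begin{enumerate}\itemsep0pt
\item[(i)] If both systems are coverable, some solution of size at most $k$ reaches every group.
\item[(ii)] If the outer system has gap $g$ and the inner system is $\zeta$-diffuse, every solution that reaches every group has size at least $g$.
\end{enumerate}
The time is polynomial in the input size, $q$, $1/\zeta$, and the numbers of groups and leaves.
\end{lemma}

\begin{proof}
The tangent to $1-e^{-x}$ at $x=1/\rho_h$ is a line $a_h^*+b_h^*x$ with $a_h^*\ge0$ and $0<b_h^*<1$. It lies above the curve, and by \eqref{eq:def},
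\[
a_h^*+b_h^*/\rho_h=1/\rho_{h+1}.
\]
For $1\le h<q$ choose rationals $a_h\in[a_h^*+\zeta,\ a_h^*+2\zeta]$ and $b_h\in[b_h^*,\ \min(1,b_h^*+\zeta)]$ with denominators $O(1/\zeta)$. If the inner system is $\zeta$-diffuse, then
\begin{equation}\label{eq:linear}
\text{every $\cF\subseteq\cS$ covers at most a fraction $a_h+b_h|\cF|/\kappa$ of $U$.}
\end{equation}

We define trees $G_1,\dots,G_q$, where $G_h$ has depth $h$ and $|U|^{h-1}$ groups of leaves. The tree $G_1$ is one arc of length $1$, and its leaf is the only group. The tree $G_{h+1}$ begins with one arc of length $a_h$. At the head of that arc we attach, for each $S\in\cS$, a copy of $G_h$ with its lengths multiplied by $b_h/\kappa$. For each $u\in U$ and each group $j$ of $G_h$, the tree $G_{h+1}$ has a group $(u,j)$. It is the union of group $j$ over the copies with $u\in S$.

Put $k_1=1$ and $k_{h+1}=a_h+b_hk_h$. If the inner system is coverable, then by induction a solution of size $k_h$ reaches every group of $G_h$. Since $a_h+b_h/\rho_h\le1/\rho_{h+1}+3\zeta$ and $b_h\le1$, induction also gives $k_h\le1/\rho_h+3(h-1)\zeta$.

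Suppose instead that the inner system is $\zeta$-diffuse. We claim that \emph{the fraction of the groups of $G_h$ that a solution reaches is at most its size}. This is clear for $G_1$. Consider a solution $T$ in $G_{h+1}$. If it omits the first arc, it reaches no group. Otherwise let $T_S$ be its part in the copy indexed by $S$, and let $t_S$ be the size of $T_S$ before scaling. For each group $j$ of $G_h$, let $\cF_j=\{S: T_S\text{ reaches }j\}$. By induction, the average of $|\cF_j|$ over $j$ is at most $\sum_St_S$. Now $T$ reaches $(u,j)$ exactly when $\cF_j$ covers $u$. By \eqref{eq:linear}, the fraction of groups it reaches is at most
\[
a_h+\frac{b_h}{\kappa}\sum_St_S=\ell(T).
\]
This proves the claim.

The final instance has, attached at its root, a copy of $G_q$ for each $S\in\cS_1$, with lengths divided by $\kappa_1$. Its groups $(u,j)$, for $u\in U_1$, are defined as before. Take $k=k_q$. Then (i) follows by using the copies indexed by a cover of $U_1$.

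For (ii), let $T$ reach every group, and define $t_S$ and $\cF_j$ as before. Every $\cF_j$ covers $U_1$, so $|\cF_j|\ge g\kappa_1$. Averaging over $j$ and using the claim gives $\sum_St_S\ge g\kappa_1$, that is, $\ell(T)\ge g$.
\end{proof}

The next lemma supplies the set systems. It combines the projection games of Moshkovitz and Raz~\cite{MR} with the reduction of Feige~\cite{Feige}, as recast by Moshkovitz~\cite{Mos}. We need its parameters in a wider range than usual, so the appendix gives a proof.

\begin{lemma}\label{lem:systems}
There is an absolute constant $c$ with the following property. Given a 3-SAT formula with $s$ clauses and integers $K\ge5$ and $X\ge1$ with $(KX)^c\le s$, one can build in time $\exp((KX)^c\ln s)$ a set system with
\[
|U|\le s^{1+o(1)}(KX)^c\,e^{(1+2/K)X}.
\]
If the formula is satisfiable, the system is coverable. Otherwise it has gap $(1-1/K)X$, and if $X\ge\ln K$ it is also $(4/K)$-diffuse.
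\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:NP}]
By Dinur and Steurer~\cite{DS} and Moshkovitz~\cite{Mos}, for every $\delta>0$ there is a polynomial-time map from formulas with $s$ clauses to set systems with $|U_1|\ge s$, such that the system is coverable if the formula is satisfiable and has gap $(1-\delta)\ln|U_1|$ otherwise.

Given a large formula, take the inner system from Lemma~\ref{lem:systems}, with a constant $K\ge12q/\delta$ and $X=\lceil\log_2K\rceil$. Then repeat clauses until the formula has at least $|U|^{q/\delta}$ of them, and take the outer system from the map above. Lemma~\ref{lem:product}, with $\zeta=4/K$, gives in polynomial time an instance with $n\le|U_1|^{1+\delta}$ groups. The sizes in its two cases differ by a factor of at least
\[
\frac{1-\delta}{1+\delta}\cdot\frac{\ln n}{1/\rho_q+\delta}.
\]
For small enough $\delta$ this exceeds $(\rho_q-\eps)\ln n$.
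\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SH}]
Suppose that such an algorithm exists. Fix a positive rational $\delta\le\eps^2/64$. We decide a formula with a large number $s$ of clauses in time $2^{O(s^{1-\delta})}$.

\paragraph{The reduction.}
Let $n$ be least such that $L(n)\ge s^{1-2\delta}$, and write $L=L(n)$. Regularity gives
\[
L\le2s^{1-2\delta},\qquad \ln n\le L^{1/C}\le s^{1/C},\qquad s\le n^2 .
\]
Let $K=\lceil\log_2n\rceil^3$. For each pair of positive integers $q,X\le\log_2n$, do the following.
\begin{enumerate}\itemsep0pt
\item Take the outer system from Lemma~\ref{lem:systems} with parameters $(K,X)$, and the inner system with parameters $(K,\lceil\log_2K\rceil)$.
\item Form their product of depth $q$, with $\zeta=4/K$. If it has more than $n$ groups, skip this pair. Otherwise repeat groups until there are exactly $n$.
\item Run the algorithm for at most $m^L$ steps. Accept if it returns a solution that reaches every group and has size less than $(1-1/K)X$.
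\end{enumerate}
The parameters in Step 1 are $(\ln n)^{O(1)}\le s^{O(1/C)}$, so Lemma~\ref{lem:systems} applies when $C$ is large.

\paragraph{Correctness.}
By Lemma~\ref{lem:product}(ii), an unsatisfiable formula is never accepted. Suppose that the formula is satisfiable. Let $q$ attain the maximum in $\Phi(n,L)$, and put
\[
y=\ln(n/L^q),\qquad X=\lfloor y-4\delta\ln n\rfloor .
\]
Lemma~\ref{lem:rho}(iii) gives $y\ge(\eps/8)\ln n$, so $X\ge(1-\eps/2)y-1$.

For large $C$ we have $|U|\le s^{1+\delta}\le L^{1+4\delta}$, and likewise $|U_1|\le L^{1+4\delta}e^X$. Since $L^q\le n$, the number of groups is at most $L^qn^{4\delta}e^X\le n$. So this pair is not skipped.

Since $q\rho_q\le q^2=o(K)$, the budget satisfies $k\le(1+o(1))/\rho_q$. By Lemma~\ref{lem:product}(i), the algorithm returns a solution that reaches every group and has size at most
\[
(1-\eps)\rho_q\,y\,k\ \le\ (1-\eps+o(1))\,y\ <\ (1-1/K)X .
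\]
So the formula is accepted.

\paragraph{Run time.}
Because $s\le n^2$ and $q\le\log_2 n$, each instance has size and construction time at most $\exp((\ln n)^{c_0})$, for an absolute constant $c_0$. Each of the $O(\log^2n)$ runs therefore takes time at most $\exp(2s^{1-2\delta+c_0/C})$. For $C\ge c_0/\delta$ the total is $2^{O(s^{1-\delta})}$, contradicting the hypothesis.
\end{proof}

\section{The threshold comes from a branching process}\label{sec:intuition}

This section explains informally why the upper and lower bounds meet. Consider a branching process in which each individual has a Poisson number of children, with mean one. The probability that a founder has descendants $q-1$ generations later is $1/\rho_q$. With a Poisson number of founders, of mean $M$, the process dies before generation $q$ with probability $e^{-M/\rho_q}$.

For one customer, the options in the $M$ plans that lead toward serving it behave at worst like this process. That is the content of Lemma~\ref{lem:survival}. So at most about $ne^{-M/\rho_q}$ customers are lost at level $q$. Each can be repaired at length $O(k/L^q)$, so the algorithm can afford to lose $L^q$ of them. This is the condition $M\ge\rho_q\ln(n/L^q)$, and it must hold for every $q$.

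The lower bound needs only the worst $q$. Each level of a hard instance hides a formula with slightly more than $L$ clauses, which multiplies the number of groups by about $L$. An algorithm that cannot decide the formula cannot coordinate its choices on that level, so they overlap like independent ones. After $q$ levels a factor $n/L^q$ remains, and the outer system converts it into the factor $\ln(n/L^q)$.

For large $q$ we have $\rho_q\approx q/2$. The worst case then has $L^q\approx\sqrt n$, which gives the constant $1/8$.

\section{Conclusion}\label{sec:conclusion}

We close with two consequences, a comparison with earlier methods, and some open problems.

\paragraph{Multi-level Facility Location.}
In $q$-level Facility Location, each customer is routed through one open facility on each of $q$ levels and pays the sum of the connection costs along its route. These costs are arbitrary and nonnegative. In some optimal solution, each open facility forwards all of its customers along one cheapest continuation, so the routes form a forest.

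Let $G$ be the tree of all partial routes, read from the top level down. Give the arc into a partial route the opening cost of its last facility. Let $c_{vj}$ be the routing cost if $v$ is a complete route, and $\infty$ otherwise. The optimal forest is a solution in $G$, and every solution in $G$ maps back without any increase in opening or routing cost. For fixed $q$, Corollary~\ref{cor:fixed} thus gives total cost at most the optimal solution's routing cost plus $(\rho_q+o(1))\ln n$ times its opening cost. The instances in Theorem~\ref{thm:NP} are $q$-level instances with connection costs $0$ and $\infty$, so the constant $\rho_q$ is optimal.

\paragraph{Quasi-polynomial time.}
In time $m^{(\ln n)^C}$, the best coefficient of $\ln^2n/\ln\ln n$ is $(1\pm o(1))/(8C)$ as $C\to\infty$. Our hard instances have $\ln m\le(\ln n)^{c_0}$. So the Satisfiability Hypothesis also excludes ratio $o(\log^2n/\log\log n)$ in any quasi-polynomial time, without the Projection Games Conjecture used in~\cite{GLL}.

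\paragraph{Comparison with earlier methods.}
Guessing many separators at once, to reduce the depth of a recursion, appears in~\cite{CP,GLL,GN,HY}. Guessing the top of the optimal tree appears in~\cite{CHK}. The decay of a survival probability with depth underlies the integrality gap of~\cite{HKKSW} and the hardness of~\cite{HK}. Sampling followed by one polishing step gives the term $\ln(n/k)$ in~\cite{Young25}.

Our upper bound adds the distance constraint~\eqref{eq:radius}, which lets polishing use partial progress at every level. Without it, our analysis would need $\rho_Q\ln n$ plans, which is four times too many when $L=n^{o(1)}$. Our lower bound adds the tangent-line lengths, which make the product lose exactly what Lemma~\ref{lem:survival} loses.

\paragraph{Open problems.}
For unbounded depth, our results do not determine the ratio when $L$ is smaller than a large power of $\log n$. In particular, is the polynomial-time threshold of undirected Group Steiner Tree of order $\log^2n$, of order $\log^2n/\log\log n$, or in between?

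Does $\Phi(n,L)$ remain the threshold when the groups are replaced by a polymatroid of rank $n$?

Both of our algorithms solve an LP. For fixed depth, can the ratio $(\rho_q+o(1))\ln n$ be reached, with no loss in cost, in time nearly linear in the size of the instance when $G$ is a tree?

\appendix

\section{Appendix}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:rho}]
(i) With $p=1/\rho_q$ we have $\rho_{q+1}=\frac12+\frac12\coth(p/2)$. The inequalities $1/z\le\coth z\le1/z+z/3$, for $z>0$, give
\[
\frac12\le\rho_{q+1}-\rho_q\le\frac12+\frac1{12\rho_q}.
\]
Summing gives $(q+1)/2\le\rho_q\le q$. Summing again, with $1/(12\rho_h)\le1/(6(h+1))$, gives the remaining bound.

(ii) For $q=\lfloor u/2\rfloor$ we have $\rho_q\ge u/4$ and $\ln(n/L^q)\ge\frac12\ln n$. This gives the lower bound. For the upper bound only $q\le u$ matters, and then
\[
\rho_q\Big(1-\frac qu\Big)\le\frac q2\Big(1-\frac qu\Big)+\frac12+\frac{\ln u}6\le\frac u8+\frac12+\frac{\ln u}6 .
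\]

(iii) The term $q=1$ is $\ln(n/L)\ge\eps\ln n$. This proves the first claim for $u<2$, and (ii) proves it for $u\ge2$. It also proves the second claim when the maximizer is $q=1$. Suppose that $q\ge2$ is a maximizer. Then $L^q\le n$. Comparing with $q'=\lfloor q/2\rfloor$ gives
\[
q\ln(n/L^q)\ \ge\ \rho_q\ln(n/L^q)\ \ge\ \rho_{q'}\ln(n/L^{q'})\ \ge\ \frac q4\cdot\frac{\ln n}2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Prune $T$ to a spanning out-tree. While its size exceeds $k$, take a lowest vertex $v$ whose subtree has length more than $k$. A \emph{branch} is an arc out of $v$ together with the subtree at its head. That subtree has length at most $k$.

If some branch has length more than $k$, output the subtree at its head, together with a shortest path from $r$ to that head, and delete the branch. Otherwise take a minimal set of branches of total length more than $k$. Their total length is at most $2k$. Output them with a shortest path from $r$ to $v$, and delete them, keeping $v$.

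Each round outputs a solution of size at most $3k$ and deletes length more than $k$. At the end, output what remains.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:derand}]
We use the method of conditional expectations. Fix the choices of the tasks one at a time, from the top down, in one plan after another. It suffices to compute the conditional expectation at each step.

For one partly fixed plan, a bottom-up pass through the choice tree computes the expected length. A similar pass computes the probability that the plan avoids a given set of vertices: average over the options of a task, and multiply over the subtasks of an option. Each pass evaluates an arithmetic formula of polynomial size, so the numbers have polynomial bit length.

The $M$ plans remain independent under the conditioning. Multiplying over them gives, for each $j$ and each value $g_{vj}$, the probability that the $j$th minimum exceeds that value. These probabilities determine its expectation.
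\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:systems}]
A \emph{projection game} is a bipartite graph with sides $A$ and $B$, alphabets $\Sigma_A$ and $\Sigma_B$, and a map $\pi_e:\Sigma_A\to\Sigma_B$ for each edge $e$. A labeling satisfies the edge $e=(a,b)$ if $\pi_e$ takes the label of $a$ to the label of $b$.

We use the following theorem of Moshkovitz and Raz~\cite{MR} (see also \cite{Mos,CHK}). There is a $c'>0$ such that, for every $\eta\ge s^{-c'}$, a formula with $s$ clauses reduces to a projection game on a biregular graph with $s^{1+o(1)}\eta^{-O(1)}$ edges, degrees $\eta^{-O(1)}$, and alphabets of size $\exp(\eta^{-O(1)})$. The time is polynomial in the sizes of the graph and the alphabets. If the formula is satisfiable, some labeling satisfies every edge. Otherwise no labeling satisfies more than a fraction $\eta$ of the edges.

Put $t_0=KX$, and apply this theorem with $\eta=1/(2K^3t_0^2)\ge(KX)^{-6}$.

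\paragraph{Tuples of edges.}
Let $d$ be the degree of the vertices in $B$, and identify the edges at each $b\in B$ with $\mathbb Z_d$. Take a prime $p$ between $\max(d,K)$ and $2\max(d,K)$. A \emph{seed} consists of $b\in B$, two residues $z_0,z_1\in\mathbb Z_p$, and $z_2\in\mathbb Z_d$. It determines $K$ edges at $b$, namely
\[
e_i=\big(z_2+((z_0+iz_1)\bmod p)\big)\bmod d\qquad(1\le i\le K).
\]
Fix $b$ and choose the rest of the seed uniformly. Then each $e_i$ is uniform. For $i\ne i'$, the pair $(e_i,e_{i'})$ takes any given value with probability at most $4/d^2$.

\paragraph{Partitions.}
Write $[K]=\{1,\dots,K\}$. A function $h:\Sigma_B\to[K]$ \emph{avoids} a partial function $g$ from $\Sigma_B$ to $[K]$ if they differ wherever $g$ is defined. We need an indexed family $\cH$ of functions such that
\begin{equation}\label{eq:avoid}
\text{each $g$ defined on $t\le t_0$ points is avoided by a fraction at least $(1-1/K)^{t+1}$ of $\cH$.}
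\end{equation}
A random function avoids such a $g$ with probability $(1-1/K)^t$, and there are at most $(K|\Sigma_B|+1)^{t_0}$ choices of $g$. By the Chernoff and union bounds, a random family of size
\[
O\big(K^2t_0\log(K|\Sigma_B|)\big)\,(1-1/K)^{-t_0}\ \le\ (KX)^{O(1)}e^{(1+2/K)X}
\]
satisfies \eqref{eq:avoid} with probability at least $1/2$. The standard pessimistic estimator for these bounds~\cite{Raghavan} finds such a family deterministically, one value at a time. Its time is polynomial in $|\cH|$ and the number of choices of $g$, hence $\exp((KX)^{O(1)})$.

\paragraph{The set system.}
The elements of $U$ are the pairs consisting of a seed and a member $h$ of $\cH$. For each $a\in A$ and $\sigma\in\Sigma_A$ there is a set $S_{a,\sigma}$. It contains an element if, for some $i$, the edge $e_i$ has endpoint $a$ and $h(\pi_{e_i}(\sigma))=i$. Let $\kappa=|A|$. The bounds on $|U|$ and on the time follow, for a large enough $c$.

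Suppose that a labeling satisfies every edge, and take the $\kappa$ sets given by its labels on $A$. Consider an element whose vertex $b$ has label $\beta$. It lies in the set taken for the endpoint in $A$ of $e_{h(\beta)}$. So the system is coverable.

\paragraph{Unsatisfiable formulas.}
Fix any $x\kappa$ sets, and let $\Lambda(a)$ be the set of labels $\sigma$ for which $S_{a,\sigma}$ is among them. For an edge $e=(a,b)$, put $\Pi(e)=\pi_e(\Lambda(a))$, and call $e$ \emph{light} if $|\Lambda(a)|\le t_0$.

Choose $b$ uniformly, and then two independent uniform edges $e,e'$ at $b$. Let $\psi$ be the probability that both are light and $\Pi(e)$ meets $\Pi(e')$. Label each $a$ by a random member of $\Lambda(a)$. Label each $b$ by $\pi_{e'}(\sigma')$, for a random edge $e'=(a',b)$ and an independent random $\sigma'\in\Lambda(a')$. Use arbitrary labels where a list is empty. In expectation this labeling satisfies a fraction at least $\psi/t_0^2$ of the edges. Hence $\psi\le\eta t_0^2$.

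For a uniform seed, write $e_i=(a_i,b)$ and $t=\sum_i|\Lambda(a_i)|$. The graph is biregular, so $\E[t]=Kx$. Call the seed \emph{good} if $t\le t_0$ and the sets $\Pi(e_1),\dots,\Pi(e_K)$ are pairwise disjoint. Then
\begin{equation}\label{eq:bad}
\Pr[\,t\le t_0\text{ and the seed is not good}\,]\ \le\ \binom K2\cdot4\psi\ \le\ \frac1K .
\end{equation}
For a good seed, let $g$ be the partial function with value $i$ on $\Pi(e_i)$. An element with this seed is uncovered exactly when its function $h$ avoids $g$. By \eqref{eq:avoid}, a fraction at least $(1-1/K)^{t+1}$ of these elements is uncovered.

If $x<(1-1/K)X$, then Markov's inequality gives $\Pr[t\le t_0]>1/K$. By \eqref{eq:bad} there is a good seed, and so there is an uncovered element. This proves the gap.

Finally suppose that $X\ge\ln K$. Then $(1-1/K)^t\le1/K$ whenever $t>t_0$. With \eqref{eq:bad} and Jensen's inequality, the uncovered fraction of $U$ is at least
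\[
\E\big[(1-1/K)^t\big]-\frac3K\ \ge\ (1-1/K)^{Kx}-\frac3K\ \ge\ e^{-(1+2/K)x}-\frac3K\ \ge\ e^{-x}-\frac4K .
\]
The last step uses $xe^{-x}\le1/2$. So the system is $(4/K)$-diffuse.
\end{proof}

\end{document}
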